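# Measure equivalence of graph products: finite vertex groups, superrigid Coxeter groups, and a one-sided classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Escalier and Horbez classified graph products of infinite groups up to measure equivalence when both defining graphs have no transvection and no partial conjugation. We strengthen their theorem in two ways. First, we allow finite vertex groups, under an explicit condition satisfied by almost every graph. We deduce that almost every right-angled Coxeter group is superrigid for measure equivalence. Second, for infinite vertex groups, we remove all hypotheses on the second graph when the first is not a join.

## 1. Introduction

Defining graphs are finite and simple, and we identify sets of vertices with induced subgraphs. Throughout, $G$ and $H$ are graph products over $\Gamma$ and $\Lambda$, with nontrivial countable vertex groups $G_v$ and $H_w$. A vertex is called *finite* or *infinite* if its group is.

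We write $\operatorname{lk}(v)$ for the set of neighbours of $v$, $\operatorname{st}(v)=\operatorname{lk}(v)\cup\{v\}$, and $S^\perp=\bigcap_{v\in S}\operatorname{lk}(v)$. A nonempty set of vertices is *irreducible* if it is not a join of two nonempty sets.

A *coupling* of two countable groups is a nonzero standard measure space with commuting free measure-preserving actions of the groups, each with a fundamental domain of finite measure. The groups are *measure equivalent* (ME) if a coupling exists. They are *orbit equivalent* (OE) if some coupling has a common fundamental domain. Equivalently, they have free probability-measure-preserving (pmp) actions with the same orbits [Ga2]. Two finite groups are OE exactly when they have the same order.

### Previous results

**Theorem** (Escalier–Horbez [EH, Theorem 1.2]). *Suppose that all vertex groups are infinite. Suppose that both graphs have at least two vertices, no transvection (no inclusion $\operatorname{lk}(v)\subseteq\operatorname{st}(w)$ with $v\ne w$), and no partial conjugation (no separating star). Then $G$ and $H$ are ME if and only if they are OE, if and only if some isomorphism $\Gamma\to\Lambda$ matches OE vertex groups.*

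Horbez and Huang had treated right-angled Artin groups in [HH1]. In [HH2] they removed the hypotheses on $\Lambda$ when both groups are right-angled Artin groups. Free products of products of free groups are classified in [DHKT], and analogues for diffuse von Neumann algebras are proved in [HI].

None of these results allows finite vertex groups. The theorem above is false for them, since the right-angled Coxeter groups of the $n$-gons, $n\ge5$, are all commensurable. The classification of right-angled Coxeter groups is described in [EH] as widely open.

### New results

**Definition 1.1.** Let $\Phi\subseteq\Gamma$. A set $S\subseteq\Gamma$ is *marked* if it is a single vertex, or if it is irreducible, has two or three vertices, and meets $\Phi$. The graph $\Gamma$ is *$\Phi$-rigid* if it has at least two vertices, has no separating star, and for every marked $S$ and every $w\notin S$,
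$$|S^\perp\setminus\operatorname{st}(w)|\ \ge\ \begin{cases}1&\text{if }w\notin\Phi,\\2&\text{if }w\in\Phi.\end{cases}$$
It is *fully rigid* if this holds with $\Phi=\Gamma$.

A graph product is *admissible* if its graph is $\Phi$-rigid for the set $\Phi$ of finite vertices, and every finite vertex is non-adjacent to some other finite vertex.

The $\emptyset$-rigid graphs are exactly those of the Escalier–Horbez theorem. That theorem is therefore the admissible case of the following one in which there is no finite vertex.

**Theorem A.** *Suppose that $G$ and $H$ are both admissible, or that $\Gamma$ and $\Lambda$ are both fully rigid and the vertex groups are arbitrary. The following are equivalent.*

1. *$G$ and $H$ are ME.*
2. *$G$ and $H$ are OE.*
3. *There is an isomorphism $\sigma:\Gamma\to\Lambda$ such that $G_v$ is OE to $H_{\sigma(v)}$ for all $v$.*

Let $X_G$ be the Cayley graph of $G$ with respect to $\bigcup_v(G_v\setminus\{1\})$. Let $W_\Gamma$ be the right-angled Coxeter group of $\Gamma$.

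**Theorem B.** *Let $\Gamma$ be fully rigid and let $K$ be any countable group.*

1. *If all $G_v$ are finite, then $K$ is ME to $G$ if and only if some homomorphism $K\to\operatorname{Aut}(X_G)$ has finite kernel and a lattice as its image.*
2. *$K$ is ME to $W_\Gamma$ if and only if some homomorphism $K\to W_\Gamma\rtimes\operatorname{Aut}(\Gamma)$ has finite kernel and finite-index image.*

The proportion of fully rigid graphs on $n$ vertices tends to $1$ (Proposition 9.1). So almost every right-angled Coxeter group is ME-superrigid. In contrast, no right-angled Artin group is [HH1].

The last result needs some terminology. A *module* is a set $T$ of vertices such that each vertex outside $T$ is adjacent to all of $T$ or to none of it. A graph is *strongly reduced* if it has no proper module with at least two vertices. By collapsing modules, every graph product over at least two vertices can be rewritten over a strongly reduced graph with at least two vertices. The assumption on $\Lambda$ below is thus only a normalization.

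A *wall* of $G$ is a conjugate of a vertex group. Let $C\subseteq X_G$ be finite, nonempty and geodesically convex. Let $\Gamma_C$ be the graph whose vertices are the walls $cG_vc^{-1}$ with $c\in C$, two distinct walls being adjacent when they commute. For $\mathsf z=cG_vc^{-1}$, put $n_C(\mathsf z)=|C\cap cG_v|$. This number does not depend on the choice of $c\in C$ (see §2).

**Theorem C.** *Suppose that all vertex groups are infinite. Let $\Gamma$ be $\emptyset$-rigid and not a join. Let $\Lambda$ be any strongly reduced graph with at least two vertices.*

*Then $G$ and $H$ are ME if and only if there are a finite nonempty convex set $C\subseteq X_G$ and an isomorphism $\Lambda\to\Gamma_C$, $w\mapsto\mathsf z_w$, such that*
$$\mathsf z_w\ \text{ is OE to }\ H_w\times\mathbb Z/n_C(\mathsf z_w)\mathbb Z\qquad\text{for all }w\in\Lambda .$$
*They are OE if and only if some isomorphism $\Gamma\to\Lambda$ matches OE vertex groups.*

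For irreducible $\Gamma$, this extends [HH2] to arbitrary infinite vertex groups.

### Method and credit

We do not use the recognition theorems of [EH]. Almost every point of a coupling defines a closure operator on parabolic subgroups, and we show that infinite marked parabolic subgroups are closed. A finite wall is not detected directly by a coupling. We recover it as an intersection of parabolic subgroups of rank two, in analogy with Whitney's theorem on line graphs.

Several ingredients come from earlier work:

- The relation $\prec$ is Sako's version [Sa] of Popa's intertwining, and parabolic supports come from [HH1].
- The proof of (S3) adapts Popa's spectral gap principle [Po].
- Recognizing complements of factors through the absence of modules is an idea of [EH].
- Section 6 follows Huang's approach to right-angled Artin groups [Hu].
- Section 7 combines the construction of [Ga2, HH1] with the idea of canonical completion [HW].

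## 2. Parabolic subgroups and walls

A word in nontrivial elements of vertex groups is *reduced* if, between any two letters from the same $G_v$, there is a letter whose vertex is outside $\operatorname{st}(v)$. A nonempty reduced word represents a nontrivial element [Gr].

For $S\subseteq\Gamma$, let $G_S=\langle G_v:v\in S\rangle$. A *parabolic* is a subgroup $P=gG_Sg^{-1}$. Its *type* is $S$, its *rank* is $|S|$, and $P^\perp=gG_{S^\perp}g^{-1}$. We use the following facts from [AM, §3].

- The type of $P$ and the group $P^\perp$ are well defined, and the normalizer of $P$ is $N(P)=P\times P^\perp$.
- Intersections of parabolics are parabolic.
- A parabolic contained in $G_S$ is $G_S$-conjugate to some $G_T$ with $T\subseteq S$. In particular, proper inclusions increase rank.

The decomposition of $S$ as a join of irreducible sets decomposes $P$ into its *factors*. A parabolic subgroup of $P$ is the product of its intersections with the factors. The normal parabolic subgroups of $P$ are the products of factors, which we call *subproducts*. They are all normalized by $N(P)$.

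A parabolic is *essential* if it has no finite factor. A proper parabolic subgroup of an essential parabolic has infinite index. Indeed, if $v\in S\setminus T$, then either $G_v$ is infinite or $v$ has a non-neighbour $x\in S$. In the second case, $G_T$ meets $\langle ab\rangle\cong\mathbb Z$ trivially for nontrivial $a\in G_v$, $b\in G_x$.

An *atom* is a minimal infinite parabolic. It is either an infinite wall or a *pair atom*, that is, a conjugate of $G_v*G_x$ with $v,x$ finite and non-adjacent. An infinite irreducible parabolic that is not an atom is *large*. A large parabolic contains a free product $A*B$ with $|A|\ge2$ and $|B|\ge3$, so it is nonamenable. A parabolic is *marked* if its type is.

### Geometry

Vertices of $X_G$ are *chambers*, cosets $gG_S$ are *residues*, and cosets $gG_v$ are *panels*. The panel $gG_v$ and its edges are *dual* to the wall $gG_vg^{-1}$. The walls $gG_vg^{-1}$, $v\in\Gamma$, are the walls *at* $g$.

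The graph $X_G$ is quasi-median, and its hyperplanes are the sets of edges dual to a given wall. In particular, $\operatorname{Aut}(X_G)$ permutes the walls. We use the following standard facts [Ge, §§2, 8], [GM, §2].

- Deleting the edges dual to a wall $\mathsf z$ cuts $X_G$ into components, called *sectors*. The group $\mathsf z$ permutes them simply transitively.
- A path is geodesic if and only if it crosses no wall twice.
- Each chamber $g$ has a *gate* $g'$ in each residue $R$. It lies on a geodesic from $g$ to any chamber of $R$, and no wall separating $g$ from $g'$ crosses $R$.
- Two disjoint residues lie in different sectors of some wall. Finitely many pairwise intersecting residues have a common chamber.

If $C$ is convex and meets a panel dual to $\mathsf z$, then $C$ contains the gates of its chambers in that panel. Hence $n_C(\mathsf z)$ is the number of sectors of $\mathsf z$ that meet $C$.

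For $P$ of type $S$, let $R(P)=\{g:P=gG_Sg^{-1}\}$. This is a coset of $G_{S\cup S^\perp}$. A wall crosses $R(P)$ exactly when it is contained in $N(P)$. Otherwise $R(P)$ lies in one of its sectors. If $P\subseteq Q$ or $P\subseteq Q^\perp$, then $R(P)\cap R(Q)\ne\emptyset$.

The *extension graph* $\Gamma^e$ has the walls as vertices, with $\mathsf y$ adjacent to $\mathsf z$ when $\mathsf y\subseteq\mathsf z^\perp$. For each component $U$ of $\Gamma^e\setminus\operatorname{st}(\mathsf z)$, the residues $R(\mathsf y)$ with $\mathsf y\in U$ lie in a single sector of $\mathsf z$. We say that this sector *contains* $U$.

**Lemma 2.1.** *Let $\Gamma$ be $\emptyset$-rigid.*

(a) *$\bigcap_{u\in\operatorname{lk}(v)}N(G_u)=G_v$ for each $v$, and a chamber is determined by the set of walls at it.*

(b) *If $L\subseteq\operatorname{st}(z)$ and $L\neq\operatorname{lk}(z)$, then $\Gamma\setminus L$ is nonempty and connected.*

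(c) *Each sector of a wall $\mathsf z$ contains exactly one component of $\Gamma^e\setminus\operatorname{st}(\mathsf z)$.*

(d) *Every module $T$ with $|T|\ge2$ satisfies $T\cup T^\perp=\Gamma$.*

*Proof.* (a) The intersection has type $\{w:\operatorname{lk}(v)\subseteq\operatorname{st}(w)\}=\{v\}$. Using two different vertices $v$ gives $\bigcap_uN(G_u)=1$, which proves the second assertion.

(b) The set $\Gamma\setminus\operatorname{st}(z)$ is nonempty and connected, and every vertex of $\operatorname{lk}(z)$ has a neighbour in it. If $z\notin L$, then $z$ has a neighbour in $\operatorname{lk}(z)\setminus L$.

(c) Let $z$ be the type of $\mathsf z$. For a chamber $g$, let $L\subseteq\operatorname{st}(z)$ be the set of types of the walls at $g$ that belong to $\operatorname{st}(\mathsf z)$. By (a), if $L\supseteq\operatorname{lk}(u)$, then $\mathsf z=gG_ug^{-1}$. In particular $L\ne\operatorname{lk}(z)$. By (b), the walls at $g$ outside $\operatorname{st}(\mathsf z)$ form a nonempty connected set.

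Two chambers of $gG_u$ share their walls of types in $\operatorname{lk}(u)$. Unless the panel is dual to $\mathsf z$, they therefore share a wall outside $\operatorname{st}(\mathsf z)$. Since sectors are connected, (c) follows.

(d) The module $T$ is not complete, because distinct vertices have distinct stars. Choose non-adjacent $x,y\in T$. A path from $y$ can leave $T$ only through $T^\perp\subseteq\operatorname{st}(x)$. So $\operatorname{st}(x)$ would separate $y$ from any vertex outside $T\cup T^\perp$. ∎

**Lemma 2.2.** *Let $\Gamma$ be $\Phi$-rigid, where $\Phi$ contains all finite vertices.*

(a) *All factors of $G$, and of $P^\perp$ for marked $P$, are large.*

(b) *If $P$ is large and not a factor of $G$, then $P$ contains an atom $A$ such that $A^\perp$ is essential and $A^\perp\not\subseteq N(P)$.*

*Proof.* (a) Let $S$ be marked. A factor $\{w\}$ of $S^\perp$ would give $S^\perp\subseteq\operatorname{st}(w)$. A factor $\{w,w'\}$ with both vertices finite would give $|S^\perp\setminus\operatorname{st}(w)|=1$. Both are excluded. A factor of $\Gamma$ with at most two vertices would give a transvection.

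(b) We may take $P=G_T$. Atoms are marked, so $A^\perp$ is always essential by (a). Suppose that $b^\perp\subseteq T\cup T^\perp$ for the type $b\subseteq T$ of every atom.

If all vertices of $T$ are infinite, then $T$ is a module, contrary to Lemma 2.1(d). So choose a finite $v\in T$ and a non-neighbour $y\in T$ of $v$. Also choose $w\notin T\cup T^\perp$. By assumption, $\operatorname{lk}(w)\cap T$ contains the type of no atom.

The set $\{v,y\}$ contains the type of an atom. Hence $w\notin\{v,y\}^\perp$, the set $S=\{v,y,w\}$ is marked, and $S^\perp\subseteq T\cup T^\perp$. Thus $S^\perp\cap T$ is a union of factors of $S^\perp$. It lies in $\operatorname{lk}(w)\cap T$, so it is empty by (a).

It follows that $S^\perp\subseteq T^\perp$. Definition 1.1 forces $T\subseteq S$, that is, $T=\{v,y\}$. As $P$ is large, $y$ is infinite. Our assumption now gives $\operatorname{lk}(y)\subseteq T^\perp\subseteq\operatorname{st}(v)$, a contradiction. ∎

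The next lemma is what detects finite walls. It holds in every graph product.

**Lemma 2.3** (Triangle lemma). *Let $D_1,D_2,D_3$ be distinct parabolics of rank two. Let $P_1,P_2,P_3$ be distinct irreducible parabolics of rank three, with $D_i\subseteq P_j$ for $i\neq j$. Then $D_1\cap D_2\cap D_3\neq1$.*

*Proof.* Comparing ranks gives $P_i\cap P_j=D_k$ whenever $\{i,j,k\}=\{1,2,3\}$.

Suppose first that all $P_i$ have the same type $T$. Then $R(P_1)$ and $R(P_2)$ are disjoint, so they lie in different sectors of a wall $\mathsf z$. Since $R(D_3)$ meets both, $\mathsf z\subseteq N(D_3)$. Since $\mathsf z\not\subseteq P_1$, we get $\mathsf z\subseteq D_3^\perp$. As $T$ is irreducible, the type of $\mathsf z$ is not in $T$.

If $\mathsf z$ crosses $R(P_3)$, it follows that $\mathsf z\subseteq P_3^\perp\subseteq D_2^\perp$. Otherwise, after possibly exchanging the indices $1$ and $2$, it separates $R(P_3)$ from $R(P_1)$. The previous argument then gives $\mathsf z\subseteq D_2^\perp$ again. So the parabolic $P_1\cap\mathsf z^\perp$ contains $D_2$ and $D_3$, and hence equals $P_1$. Then $\mathsf z$ crosses $R(P_1)$, a contradiction.

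We may therefore assume that $P_3=G_T$ and that neither $P_1$ nor $P_2$ has type $T$. Let $r:G\to G_T$ be the retraction killing the other vertex groups. It sends a parabolic of type $S$ to one of type $S\cap T$. So $r(P_1)$ has rank at most two and contains $D_2$, whence $r(P_1)=D_2$. Likewise $r(P_2)=D_1$. Thus
$$r(D_3)\subseteq D_1\cap D_2\subseteq P_2\cap P_1=D_3 .$$
The types of $D_2$ and $D_3$ are two-element subsets of the type of $P_1$, so they intersect. The type of $D_3$ therefore meets $T$, and $r(D_3)\ne1$. ∎

## 3. Supports in a coupling

Fix a coupling $(\Omega,m)$ of $G$ and $H$. All subgroups in this section are parabolic. There are countably many of them, so we may discard an invariant null set whenever needed.

For $A\le G$ and $Q\le H$, an *$(A,Q)$-set* is a measurable $A\times Q$-invariant set $Z\subseteq\Omega$ with $m(Q\backslash Z)<\infty$. Write $A\prec_\omega Q$ if $\omega$ lies in the essential union of all $(A,Q)$-sets. We use the same terminology with $G$ and $H$ exchanged.

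An $(A,Q)$-set $Z$ defines an $A$-invariant, $H$-equivariant map
$$\zeta_Z(\omega)=\{hQ\in H/Q:h^{-1}\omega\in Z\}.$$
Its values are almost surely finite, because $\int_{H\backslash\Omega}|\zeta_Z|=m(Q\backslash Z)$. There is a converse:

> (★) If $\zeta$ is a measurable, $A$-invariant, $H$-equivariant map from $\Omega$ to the finite subsets of a countable $H$-set with parabolic stabilizers, then almost surely $A\prec_\omega\operatorname{Stab}(e)$ for all $e\in\zeta(\omega)$.

Indeed, the set $\{\omega:e\in\zeta(\omega),\ |\zeta(\omega)|\le n\}$ has $\operatorname{Stab}(e)$-covolume at most $n\,m(H\backslash\Omega)$.

Applying (★) to $\zeta_{Z_1}\times\zeta_{Z_2}$ shows that $A\prec_\omega Q_1$ and $A\prec_\omega Q_2$ imply $A\prec_\omega Q_1\cap Q_2$. Also $A\prec_\omega H$ always holds. So there is a smallest parabolic $s_\omega(A)\le H$ with $A\prec_\omega s_\omega(A)$. It depends measurably on $\omega$, and
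$$s_{(g,h)\omega}(gAg^{-1})=h\,s_\omega(A)\,h^{-1}.\tag{1}$$
Define $t_\omega(Q)\le G$ symmetrically. We usually omit the index $\omega$. Note that $s(1)=1$ and $t(1)=1$.

**Proposition 3.1.** *The following statements, and their symmetric versions, hold almost surely.*

**(S1)** *The map $s$ preserves inclusions and takes essential values. If $A$ is infinite, then $s(A)\ne1$. If $A$ is essential, then $A\subseteq ts(A)$.*

**(S2)** *If $B\subseteq N(A)$, then $s(B)\subseteq N(s(A))$.*

**(S3)** *If $B$ is nonamenable, so is $s(B)$. If moreover $A\subseteq B^\perp$ and $s(B)\subseteq s(A)$, then $s(B)$ has a factor of rank one.*

**(S4)** *If $s$ takes the same value $Q$ on all walls of $G$, then $s(G)\subseteq N(Q)$.*

*Proof.* (S1) Monotonicity is clear. Removing a finite factor from $Q$ preserves finiteness of covolume, so $s(A)$ is essential.

For the other assertions, it suffices to show that $A\cap ts(A)$ has finite index in $A$. Let $Z$ be an $(A,Q)$-set and $Z'$ a $(Q,A')$-set with $m(Z\cap Z')>0$. The $Q$-invariant map $\zeta_{Z'}$ pushes the measure on $Q\backslash Z$ to a finite $A$-invariant measure on the finite subsets of $G/A'$. Some subset containing the coset $A'$ has positive mass, and hence has finite $A$-orbit. So $[A:A\cap A']<\infty$.

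(S2) Apply (★) to the $B$-invariant map $\omega\mapsto\{s_\omega(A)\}$.

(S4) Apply (★) to the $G$-invariant map that equals $\{Q\}$ where a common value $Q$ exists, and is empty elsewhere.

(S3) We begin with a criterion for amenability. Let $Z'$ be a non-null $(B,Q)$-set and $E$ a countable free $Q$-set. Let $\mu_n$ be measurable $Q$-equivariant maps from $Z'$ to the measures of mass at most $1$ on $E$. Suppose that almost everywhere
$$\|\mu_n(\omega)\|_1\to1,\qquad\|\mu_n(b\omega)-\mu_n(\omega)\|_1\to0\quad(b\in B).\tag{2}$$
Then $B$ is amenable. To see this, let $E_0$ be a transversal for the $Q$-orbits in $E$, and put $\psi_n(\omega)=\mu_n(\omega)(E_0)$. Dominated convergence on $Q\backslash Z'$ gives $\int_{Z'}\psi_n\to m(Q\backslash Z')>0$ and $\|\psi_n\circ b-\psi_n\|_{L^1(Z')}\to0$. If $Y$ is a $B$-fundamental domain in $Z'$, the functions $b\mapsto\int_{bY}\psi_n$ satisfy Reiter's condition after normalization.

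If $Q$ is amenable, we obtain (2) from $\mu_n(\omega)=p(\omega)\nu_n$, where $p:Z'\to Q$ is equivariant and $(\nu_n)$ is a Reiter sequence on $Q$. This proves the first assertion.

For the second, suppose that $Z=\{\omega:s_\omega(B)=Q\subseteq s_\omega(A)\}$ is non-null, where $Q\neq1$ has no factor of rank one. After translating, $Q=H_T$. Put $N=Q\times Q^\perp$. By (1), $Z$ is invariant under $A$, $B$ and $N$. Its translates by distinct cosets of $N$ are disjoint, so $m(N\backslash Z)<\infty$.

For $w\in T$, let $\mathcal T_w$ be the Bass–Serre tree of
$$Q=H_{T\setminus\{w\}}*_{H_{T\cap\operatorname{lk}(w)}}H_{T\cap\operatorname{st}(w)} .$$
Its vertex and edge stabilizers are proper parabolic subgroups of $Q$. Let $N$ act through its projection to $Q$, and choose a measurable $N$-equivariant map $o_w$ from $Z$ to the vertices of $\mathcal T_w$. We claim that
$$\inf_{a\in A}\ \sum_{w\in T}\int_{N\backslash Z}e^{-d(o_w(\omega),\,o_w(a\omega))}\,dm=0.\tag{3}$$

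The kernel $e^{-d}$ on a tree is positive definite [BHV, Appendix C]. So $N$ acts unitarily on a Hilbert space $\mathcal H_w$ densely spanned by vectors $\xi_x$, indexed by the vertices of $\mathcal T_w$, with $\langle\xi_x,\xi_y\rangle=e^{-d(x,y)}$. The group $A$ acts unitarily on the space of $N$-equivariant maps $Z\to\bigoplus_w\mathcal H_w$ that are square integrable modulo $N$. The sum in (3) is a matrix coefficient of the vector $\omega\mapsto(\xi_{o_w(\omega)})_w$.

If (3) fails, the element of least norm in the closed convex hull of the orbit of this vector is a nonzero $A$-invariant vector $\eta$. Where $\eta_w(\omega)\neq0$, the function $x\mapsto|\langle\eta_w(\omega),\xi_x\rangle|$ is nonzero and tends to $0$ as $x$ leaves bounded sets. The set where it exceeds half its supremum is thus nonempty and bounded. Its circumcentre is a vertex or an edge midpoint, and depends $A$-invariantly and $N$-equivariantly on $\omega$. A non-null level set of this map is an $(A,Q_0\times Q^\perp)$-set contained in $Z$, with $Q_0\subsetneq Q$. This contradicts $Q\subseteq s_\omega(A)$, and proves (3).

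So there are $a_n\in A$ such that, for every $w$, the length of the geodesic $I_{n,w}(\omega)=[o_w(\omega),o_w(a_n\omega)]$ tends to infinity in measure on $N\backslash Z$. Fix $b\in B$ and put $\delta(\omega)=d(o_w(\omega),o_w(b\omega))$. Since $a_n$ commutes with $b$, the edge sets satisfy
$$|I_{n,w}(b\omega)\,\triangle\, I_{n,w}(\omega)|\le\delta(\omega)+\delta(a_n\omega).$$
The right side is bounded in measure uniformly in $n$, because $a_n$ preserves the measure.

Let $E$ be the product over $w\in T$ of the edge sets of the trees $\mathcal T_w$. The group $Q$ acts freely on $E$, since a stabilizer is a parabolic whose type omits every $w\in T$. Let $\mu_n(\omega)$ be the uniform probability measure on $\prod_wI_{n,w}(\omega)$, or $0$ if this set is empty. Then (2) holds in measure, and hence almost everywhere along a subsequence. Restricting to a non-null $(B,Q)$-set inside $Z$ shows that $B$ is amenable, a contradiction. ∎

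## 4. Closed parabolic subgroups

In §§4–5 we work in one of two settings.

- **Setting A:** the hypotheses of Theorem A. On both sides, $\Phi$ is the set of finite vertices in the admissible case, and the set of all vertices in the fully rigid case.
- **Setting C:** the hypotheses of Theorem C, with $\Phi=\emptyset$ for $\Gamma$.

Fix $\omega$ satisfying Proposition 3.1. Both $G$ and $H$ are essential, so (S1) gives $s(G)=H$ and $t(H)=G$.

Call a parabolic *thick* if it is essential, reducible and nonamenable. Then:
$$\text{if }M\text{ is thick, }s(M)\text{ is thick or is a nonamenable wall.}\tag{4}$$
Indeed, write $M=A\times B$ with $A$ infinite and $B$ nonamenable. If $s(M)$ is irreducible, its nontrivial normal parabolic subgroups $s(A)$ and $s(B)$ both equal it, and (S3) applies. The same holds for $t$.

In Setting C, the group $H=s(G)$ is nonamenable and $t(H)=G$ is large. By (4), $H$ is irreducible, and hence large. The conclusion of Lemma 2.2(b) also holds for $H$, because $\Lambda$ is strongly reduced and all its vertices are infinite. So in both settings, **all factors of $G$ and $H$ are large, and Lemma 2.2(b) holds on both sides.**

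Call $P\le G$ *closed* if $ts(P)=P$, and define closed subgroups of $H$ symmetrically. Closed parabolics are essential. The maps $s$ and $t$ are inverse order-preserving bijections between the closed parabolics of $G$ and those of $H$.

For essential $P$, the increasing sequence $(ts)^n(P)$ stabilizes at the smallest closed parabolic $\overline P$ containing $P$. We have $\overline{s(P)}=s(\overline P)$. By (S1) and (S2),
$$B\text{ essential and }B\subseteq N(P)\quad\Longrightarrow\quad B\subseteq N(ts(P))\ \text{ and }\ B\subseteq N(\overline P).\tag{5}$$

**Lemma 4.1.** *Let $P=P_1\times P_2$ be closed, where $P_1$ is a large factor and $P_2$ is the product of the other factors. Then $P_2$ is closed, and $s(P)=Q_1\times s(P_2)$ for a large factor $Q_1$. The symmetric statement also holds.*

*Proof.* Put $Q=s(P)$. Consider the following property of $P$:

> (∗) For each large factor $P_1$ of $P$, the subproduct $s(P_2)$ of $Q$ omits some large factor of $Q$.

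It suffices to prove (∗) for $P$ and its symmetric version for $Q$. Indeed, then $s(P_2)\subseteq Q_2$ for the complement $Q_2$ of a large factor. The subproduct $t(Q_2)$ of $P$ is proper and contains $P_2$, so it equals $P_2$. Hence $Q_2\subseteq st(Q_2)=s(P_2)\subseteq Q_2$, and the conclusion follows.

For $P=G$ and $Q=H$, property (∗) follows from (S3), since $s(P_1)\not\subseteq s(P_2)$. Thus $s$ maps the complements of the factors of $G$ bijectively to the complements of the factors of $H$. A factor is the intersection of the complements of the other factors. So for each factor $G_1$ of $G$, the nontrivial subproduct $s(G_1)$ is a single factor of $H$, and $s(G_1^\perp)=s(G_1)^\perp$.

Now let $P$ be any closed parabolic. If $P_1$ is a factor of $G$, then $s(P_2)$ omits the large factor $s(P_1)$.

Otherwise, choose an atom $A\subseteq P_1$ as in Lemma 2.2(b). We claim that $s(A)$ is not normal in $Q$. If it were, $ts(A)$ would be a subproduct of $P$ containing $A$, and so would have $P_1$ as a factor. Then (5) would give $A^\perp\subseteq N(ts(A))\subseteq N(P_1)$, contrary to the choice of $A$.

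So some factor $Q_1$ of $Q$ satisfies $1\neq s(A)\cap Q_1\neq Q_1$. This intersection is infinite because $s(A)$ is essential, and hence $Q_1$ is large. By (S2), $s(P_2)$ normalizes $s(A)$, whereas $Q_1$ does not. So $s(P_2)$ omits $Q_1$. The argument for $Q$ is the same. ∎

In particular, $s$ and $t$ send large closed parabolics to large closed parabolics.

**Proposition 4.2.** *Every infinite marked parabolic of $G$ is closed. In Setting A, the same holds for $H$.*

*Proof.* **Step 1.** *If $P\le G$ is infinite, marked and not closed, then $\overline P$ is large and $P\times(P^\perp\cap\overline P)$ is thick.* By symmetry, this will also hold for $H$ in Setting A.

Write $\overline P=K\times K_0$, where $K$ is the factor containing $P$. Then $K_0\subseteq P^\perp$. By Lemma 2.2(a) and (5), $P^\perp$ normalizes $\overline P$, and hence $K_0$. So $K_0$ is a subproduct of $P^\perp$, and all its factors are large. By Lemma 4.1 and the minimality of $\overline P$, we have $K_0=1$. As $K$ properly contains $P$, it is large.

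Since $P^\perp\subseteq K\times K^\perp$, the group $P^\perp\cap K$ is a subproduct of $P^\perp$. Suppose it is trivial. Then the types $S\subsetneq T$ of $P$ and $K$ satisfy $S^\perp\subseteq\operatorname{st}(w)$ for $w\in T\setminus S$, contrary to Definition 1.1. So it is a nonempty product of large factors, which proves Step 1.

**Step 2.** *Let $K\le G$ be closed and large, and put $K'=s(K)$. If $M\subseteq K$ is thick and $\overline M=K$, then $s(M)$ lies in a thick parabolic $M'\subseteq K'$. The symmetric statement also holds.*

By (4), we may assume that $s(M)$ is a nonamenable wall $\mathsf w$. Then $\overline{\mathsf w}=K'\ne\mathsf w$. Put $M'=\mathsf w\times(\mathsf w^\perp\cap K')$. In Setting A, this is thick by Step 1. The same argument proves the symmetric statement in both settings.

It remains to exclude $\mathsf w^\perp\cap K'=1$ in Setting C. In that case $N(\mathsf w)\cap K'=\mathsf w$. By (S1) and (S2), for adjacent walls $\mathsf u,\mathsf u'\subseteq K$,
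$$s(\mathsf u)=\mathsf w\ \Longrightarrow\ s(\mathsf u')=\mathsf w.\tag{6}$$
After conjugating, $M=G_S$ and $K=G_T$. Let $T_0$ be the connected component of $T$ containing the join $S$. By (6), every $u\in T_0$ satisfies $s(G_u)=\mathsf w=s(M)$, so $\overline{G_u}=K$. By (5), $\operatorname{lk}(u)\subseteq T\cup T^\perp$, and hence $\operatorname{lk}(u)\setminus T_0=T^\perp$. Thus $T_0$ is a module.

By Lemma 2.1(d) and the irreducibility of $\Gamma$, we get $T_0=\Gamma$. So $K=G$, $K'=H$ and $N(\mathsf w)=\mathsf w$. The graph $\Gamma$ is connected, and so is $\Gamma^e$, because adjacent chambers share a wall. By (6), $s$ takes the value $\mathsf w$ on all walls. Now (S4) gives $H\subseteq\mathsf w$, which is false.

**Step 3.** Suppose that $P$ is infinite, marked and not closed, and put $K=\overline P$. By Step 1, there is a maximal thick parabolic $M$ with $P\subseteq M\subseteq K$. It satisfies $\overline M=K$. Step 2 gives a thick $M'$ with $s(M)\subseteq M'\subseteq K'$, and then $\overline{M'}=K'$. Applying Step 2 again gives a thick $M''$ with
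$$M\subseteq ts(M)\subseteq t(M')\subseteq M''\subseteq K .$$
By maximality $M=M''$. So $M$ is closed, and $M=K$. But $M$ is reducible and $K$ is not. ∎

## 5. Recovering the walls

**Proposition 5.1.** *In both settings there are isomorphisms $F_\omega:\Gamma^e\to\Lambda^e$, defined for almost every $\omega$ and depending measurably on $\omega$, such that*
$$F_{(g,h)\omega}(g\mathsf vg^{-1})=hF_\omega(\mathsf v)h^{-1}.$$

We define $F=F_\omega$ by formulas in $s_\omega$. Measurability and equivariance then follow from those of $s_\omega$.

### Proof in Setting C

Each wall $\mathsf v$ of $G$ is closed. So $s(\mathsf v)$ is a minimal nontrivial closed parabolic, and it is different from $H$. Every wall $\mathsf w\subseteq s(\mathsf v)$ has closure $s(\mathsf v)$, so $\mathsf w^\perp\subseteq N(s(\mathsf v))$ by (5). The type of $s(\mathsf v)$ is therefore a proper module, and hence a single vertex.

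Put $F(\mathsf v)=s(\mathsf v)$. By (S2) for $s$ and $t$, this embeds $\Gamma^e$ as an induced subgraph of $\Lambda^e$.

To prove surjectivity, fix a wall $\mathsf w$ of $H$. Let $Z$ be the $G\times\mathsf w$-invariant set of those $\omega$ for which $\mathsf w$ is not in the image of $F_\omega$. Let $\omega\in Z$. Since $\mathsf w\subseteq st(\mathsf w)$, the group $t(\mathsf w)$ is neither trivial nor a wall. So its type contains two distinct vertices $v,v'$.

Put $\mathcal L=F^{-1}(\operatorname{st}(\mathsf w))$. For $\mathsf u\in\mathcal L$, (S2) gives $t(\mathsf w)\subseteq N(\mathsf u)$. So the type of $\mathsf u$ lies in $\operatorname{st}(v)\cap\operatorname{st}(v')$. This set contains the link of no vertex. By Lemma 2.1(b), the walls at any chamber that lie outside $\mathcal L$ form a nonempty connected set. Adjacent chambers share such a wall. So $\Gamma^e\setminus\mathcal L$ is connected.

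Its image under $F$ is contained in one sector $\Sigma(\omega)$ of $\mathsf w$. The map $\Sigma$ is $G$-invariant and $\mathsf w$-equivariant. It pushes the measure on $G\backslash Z$ to a finite $\mathsf w$-invariant measure on the set of sectors. The infinite group $\mathsf w$ acts freely on this set, so $Z$ is null. ∎

### Proof in Setting A

All atoms are closed, so they are exactly the minimal nontrivial closed parabolics. Hence $s$ sends atoms to atoms. Together with Lemma 4.1, this shows that $s$ preserves irreducibility of closed parabolics. All the statements below also hold for $t$.

**Step 1.** *Almost surely, $s$ sends pair atoms to pair atoms and infinite walls to infinite walls.*

By symmetry, it suffices to prove the first assertion. Let $D=G_{\{v,x\}}$ be a pair atom and $\mathsf w$ an infinite wall. Suppose that $Z=\{\omega:s_\omega(D)=\mathsf w\}$ is non-null.

Choose $y\in\operatorname{lk}(v)\setminus\operatorname{st}(x)$. If $y$ is infinite, put $b=\{y\}$. Otherwise put $b=\{y,y'\}$, where $y'\in\operatorname{lk}(v)\setminus\operatorname{st}(y)$. Let $b'=b\cup\{x\}$.

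Both $G_b$ and $G_{b'}$ are infinite and marked, and hence closed. Neither is normalized by $D$, since $x\notin b\cup b^\perp$ and $v\notin b'\cup b'^\perp$. On $Z$ we have $t(\mathsf w)=D$. By (S2), $\mathsf w$ normalizes neither $s(G_b)$ nor $s(G_{b'})$. The intersecting residues $R(s(G_b))$ and $R(s(G_{b'}))$ therefore lie in one sector $\Sigma(\omega)$ of $\mathsf w$.

Now $G_v$ normalizes $G_b$, and $G_x$ normalizes $G_{b'}$. By (1), the map $\Sigma$ is $D$-invariant and $\mathsf w$-equivariant. Since $t(\mathsf w)=D$ on $Z$, there is a non-null $(\mathsf w,D)$-set $Z'\subseteq Z$. Pushing forward the measure on $D\backslash Z'$ gives a nonzero finite $\mathsf w$-invariant measure on the sectors of $\mathsf w$. This is impossible.

**Step 2.** *If $P$ is marked of rank two or three, then $s(P)$ is marked of the same rank.*

Call an infinite marked $P$ *good* if $s(P)$ has the same rank as $P$ and its type meets $\Phi$. Suppose that $P$ is good and $P'\supseteq P$ is marked, with rank one larger. Since $s(P')$ is irreducible, we can add one vertex to $s(P)$ to obtain an irreducible $Q$ with $s(P)\subsetneq Q\subseteq s(P')$. This $Q$ is marked, and hence closed. So $P\subsetneq t(Q)\subseteq P'$, which forces $Q=s(P')$. Thus $P'$ is good.

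Every marked set of size three contains a marked set of size two. It therefore suffices to treat rank two. Pair atoms are good by Step 1. In the fully rigid case infinite walls are good too, and we are done.

In the admissible case, it remains to treat $G_{\{v,y\}}$ with $v$ finite and $y$ infinite. Choose a finite non-neighbour $x$ of $v$. Then $G_{\{v,x,y\}}$ is good, and the type of its image contains two finite vertices. In the chain
$$s(G_y)\subsetneq s(G_{\{v,y\}})\subsetneq s(G_{\{v,x,y\}}),$$
the middle term must have rank two. Its type contains at least one of these two finite vertices. So $G_{\{v,y\}}$ is good.

**Step 3.** *Definition of $F$.*

For an infinite wall, put $F(\mathsf v)=s(\mathsf v)$. For a finite wall, put
$$F(\mathsf v)=\bigcap\{s(D):D\supseteq\mathsf v\text{ irreducible parabolic of rank two}\}.$$
We show that this is a finite wall. Let $v$ be the type of $\mathsf v$. The groups $D$ in the intersection are
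$$D_{g,x}=gG_{\{v,x\}}g^{-1},\qquad g\in R(\mathsf v),\quad x\notin\operatorname{st}(v).$$
There are at least three vertices $x\notin\operatorname{st}(v)$, because each of them has two neighbours outside $\operatorname{st}(v)$.

Fix $g$, and take any three such vertices. By Step 2, Lemma 2.3 applies to the images of the three groups $D_{g,x}$ and of the three groups $gG_{\{v,x,x'\}}g^{-1}$. So any three of the groups $s(D_{g,x})$ intersect nontrivially. Two distinct ones intersect in rank at most one. Hence they all contain one wall $\mathsf w_g$, which is the intersection of any two of them.

Suppose that $g'\in gG_u$ with $u\in\operatorname{st}(v)$. Then $D_{g,x}=D_{g',x}$ for at least two values of $x$. This holds for all $x$ if $u=v$, and for $x\in\operatorname{lk}(u)\setminus\operatorname{st}(v)$ otherwise. So $\mathsf w_g$ is constant on $R(\mathsf v)$, and it equals $F(\mathsf v)$. This wall is finite, because $t(F(\mathsf v))\subseteq\bigcap_xD_{g,x}=\mathsf v$.

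Define $F'$ from $t$ in the same way. For finite $\mathsf v$, Step 2 gives $F'F(\mathsf v)\subseteq\bigcap_x ts(D_{g,x})=\mathsf v$. It follows by symmetry that $F$ and $F'$ are inverse bijections.

**Step 4.** *$F$ preserves adjacency.*

After conjugating, consider $G_u$ and $G_v$ with $u,v$ adjacent. Put $b=\{v\}$ if $v$ is infinite, and otherwise $b=\{v,x\}$ with $x\in\operatorname{lk}(u)\setminus\operatorname{st}(v)$. Put $a=\{u\}$ if $u$ is infinite, and otherwise $a=\{u,y\}$ with $y\in b^\perp\setminus\operatorname{st}(u)$.

Then $G_a$ and $G_b$ are closed and irreducible, and $a\subseteq b^\perp$. The irreducible group $s(G_a)$ lies in $s(G_b)\times s(G_b)^\perp$ but not in $s(G_b)$. So it lies in $s(G_b)^\perp$. Since $F(G_u)\subseteq s(G_a)$ and $F(G_v)\subseteq s(G_b)$, these two walls are adjacent. The same argument applies to $F'$. ∎

## 6. Recovering the chambers

For $w\in\Lambda$, let $n_w$ be the number of components of $\Lambda^e\setminus\operatorname{st}(H_w)$ contained in a sector of $H_w$. It does not depend on the sector, since $H_w$ permutes the sectors transitively.

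**Proposition 6.1.** *Let $\Gamma$ be $\emptyset$-rigid, and let $F:\Gamma^e\to\Lambda^e$ be an isomorphism. There is a unique map $\phi:G\to H$ with $\phi(R(\mathsf z))\subseteq R(F\mathsf z)$ for every wall $\mathsf z$. It has the following properties, where $w$ denotes the type of $F\mathsf z$.*

(a) *It maps each panel dual to $\mathsf z$ onto a panel dual to $F\mathsf z$, and is $n_w$-to-one there.*

(b) *Each fibre $C=\phi^{-1}(h)$ is finite, nonempty and convex. The map $F$ sends $\Gamma_C$ onto the set of walls at $h$, and $n_C(\mathsf z)=n_w$ for $\mathsf z\in\Gamma_C$.*

*Proof.* Let $\mathsf u,\mathsf v$ be walls at a chamber $g$. If $R(F\mathsf u)$ and $R(F\mathsf v)$ were disjoint, they would lie in different sectors of some wall $F\mathsf z$. Then $\mathsf u$ and $\mathsf v$ would lie in different components of $\Gamma^e\setminus\operatorname{st}(\mathsf z)$, contrary to Lemma 2.1(c). So the residues $R(F\mathsf u)$, for $\mathsf u$ at $g$, have a common chamber $\phi(g)$.

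Fix $\mathsf z$, and let $U$ be the component of $\Gamma^e\setminus\operatorname{st}(\mathsf z)$ contained in the sector of $g$. Some wall at $g$ belongs to $U$. So $\phi(g)$ lies in the sector of $F\mathsf z$ containing $F(U)$. A chamber is determined by its sectors, so $\phi$ is unique.

This description also shows that $\phi$ induces a map from the sectors of $\mathsf z$ to the sectors of $F\mathsf z$. By Lemma 2.1(c), every fibre of this map has cardinality $n_w$, and in particular $n_w\geq1$. If $F\mathsf z$ separates $\phi(g)$ from $\phi(g')$, then $\mathsf z$ separates $g$ from $g'$. Assertion (a) follows.

We next claim:

> (†) If $\phi(g)\in R(F\mathsf z)$, then the gate $g'$ of $g$ in $R(\mathsf z)$ satisfies $\phi(g')=\phi(g)$.

Indeed, a wall $F\mathsf y$ separating these two images would cross $R(F\mathsf z)$. Then $\mathsf y$ would cross $R(\mathsf z)$ and separate $g$ from $g'$, which is impossible.

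By (†) and (a), the image of $\phi$ contains every panel that it meets. So $\phi$ is onto. By (†) again, $F(\Gamma_C)$ is exactly the set of walls at $h$. In particular $\Gamma_C$ is finite, and so $C$ is finite by Lemma 2.1(a).

Let $g$ lie on a geodesic between $c,c'\in C$. For each wall, $g$ is in the sector of $c$ or that of $c'$. So no wall separates $\phi(g)$ from $h$, and $C$ is convex. Finally, (a) applied to a panel meeting $C$ gives $n_C(\mathsf z)=n_w$. ∎

### Necessity in Theorems A and C

Let $\Omega$ be a coupling. Propositions 5.1 and 6.1 give a measurable family of maps $\phi_\omega:G\to H$ with
$$\phi_{(g,h)\omega}(gx)=h\,\phi_\omega(x).$$
Put $C_\omega=\phi_\omega^{-1}(1)$. On some non-null set, $C_\omega$ has a constant value $C$, and each wall $F_\omega^{-1}(H_w)$ has a constant value $\mathsf z_w$. By Proposition 6.1(b), the map $w\mapsto\mathsf z_w$ is an isomorphism $\Lambda\to\Gamma_C$.

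Fix $w$. Write $\mathsf z_w=cG_vc^{-1}$ with $c\in C$, and put $n=n_w=n_C(\mathsf z_w)$. The set
$$\Omega_w=\{\omega:\phi_\omega(cG_v)=H_w\}$$
is non-null and invariant under $\mathsf z_w\times H_w$. Its subset $Y=\{\omega\in\Omega_w:\phi_\omega(c)=1\}$ is an $H_w$-fundamental domain. It has finite measure, because $\{\omega:\phi_\omega(c)=1\}$ is an $H$-fundamental domain in $\Omega$.

By Proposition 6.1(a), $Y$ meets each $\mathsf z_w$-orbit in $\Omega_w$ in exactly $n$ points. Using a Borel linear order, partition $Y$ into $\mathsf z_w$-fundamental domains $Y_i$, $i\in\mathbb Z/n\mathbb Z$. Then $\bigsqcup_iY_i\times\{i\}$ is a common fundamental domain for $\mathsf z_w$ and $H_w\times\mathbb Z/n\mathbb Z$ acting on $\Omega_w\times\mathbb Z/n\mathbb Z$. So these groups are OE. This proves necessity in the ME statement of Theorem C.

The $H$-fundamental domain $\{\omega:\phi_\omega(1)=1\}$ meets the $G$-orbit of $\omega$ in $|C_\omega|$ points. Therefore
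$$m(H\backslash\Omega)=\int_{G\backslash\Omega}|C_\omega|\,dm .$$
For an OE coupling this forces $|C_\omega|=1$ almost surely. Then $\Gamma_C\cong\Gamma$ and $n_C\equiv1$. This proves necessity in the OE statement of Theorem C.

In Setting A we have $|\Gamma|\le|\Gamma_C|=|\Lambda|$ for every fibre $C$, and by symmetry $|\Gamma|=|\Lambda|$. So all chambers of a fibre have the same walls, and fibres are singletons by Lemma 2.1(a). This proves $(1)\Rightarrow(3)$ in Theorem A. By Proposition 6.1(a), it also shows that
$$\text{in Setting A, }\phi_\omega\text{ is almost surely a graph isomorphism }X_G\to X_H.\tag{7}$$

## 7. Constructing couplings

**Proposition 7.1.** *Let $G$ be any graph product, and let $C\subseteq X_G$ be finite, nonempty and convex. Let $H$ be a graph product over $\Gamma_C$ such that each $\mathsf z\in\Gamma_C$ is OE to $H_{\mathsf z}\times\mathbb Z/n_C(\mathsf z)\mathbb Z$. Then $G$ is OE to $H\times\mathbb Z/|C|\mathbb Z$. In particular, $G$ is ME to $H$.*

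The case $|C|=1$ is [HH1, Proposition 4.2].

*Proof.* For $\mathsf z\in\Gamma_C$ of type $v$, let $I_{\mathsf z}$ be the set of sectors of $\mathsf z$ meeting $C$. Let $\Sigma_{\mathsf z}(c)$ denote the sector containing $c$. We can choose free pmp actions
$$H_{\mathsf z}\curvearrowright Y_{\mathsf z},\qquad G_v\curvearrowright Y_{\mathsf z}\times I_{\mathsf z}$$
such that the $G_v$-orbits are the sets $H_{\mathsf z}y\times I_{\mathsf z}$. To do so, take the given orbit equivalence, let $Y_{\mathsf z}$ be the quotient by the finite cyclic factor, and choose a measurable section.

Let $H$ act diagonally on $Y=Y_0\times\prod_{\mathsf z}Y_{\mathsf z}$. Here the action on $Y_0$ is free and pmp, and the action on $Y_{\mathsf z}$ is through the retraction $H\to H_{\mathsf z}$.

*The action of $G$.* Let $a\in G_v$ and $(y,c)\in Y\times C$, and put $\mathsf z=cG_vc^{-1}$. Write
$$a\cdot(y_{\mathsf z},\Sigma_{\mathsf z}(c))=(hy_{\mathsf z},\Sigma'),\qquad h\in H_{\mathsf z}.$$
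Let $c'$ be the chamber of $cG_v$ in the sector $\Sigma'$. It belongs to $C$ by convexity. Put $a\cdot(y,c)=(hy,c')$. This defines a free pmp action of $G_v$ on $Y\times C$.

Suppose that $u$ is adjacent to $v$. The move above changes neither the wall $\mathsf y=cG_uc^{-1}$, nor $y_{\mathsf y}$, nor $\Sigma_{\mathsf y}(c)$. The groups $H_{\mathsf y}$ and $H_{\mathsf z}$ commute, and a chamber of $cG_uG_v$ is determined by its sectors for $\mathsf y$ and $\mathsf z$. So the actions of $G_u$ and $G_v$ commute, and we obtain an action of $G$.

Its orbits are the sets $Hy\times C$. Indeed, we can move along any edge of the connected set $C$ without changing $y$. At a chamber of $C\cap R(\mathsf z)$, we can apply any element of $H_{\mathsf z}$ to $y$. These sets are also the orbits of a free action of $H\times\mathbb Z/|C|\mathbb Z$. It remains to prove that $G$ acts freely.

*Freeness.* Suppose that a nonempty reduced word $a_k\cdots a_1$, with $a_l\in G_{v_l}$, fixes $(y,c_0)$. Step $l$ uses a wall $\mathsf z_l$ of type $v_l$, applies some $h_l\in H_{\mathsf z_l}$, and moves $c_{l-1}$ to $c_l$. Both chambers lie in $R(\mathsf z_l)$. Since $G_{v_l}$ acts freely, either $h_l\ne1$ or the step crosses $\mathsf z_l$. We have $c_k=c_0$ and $h_k\cdots h_1=1$.

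If all $h_l$ were trivial, then $c_0^{-1}c_k$ would be represented by a nonempty reduced word. So the nontrivial $h_l$ form a nonempty word, which cannot be reduced in $H$. Hence there are $i<j$ with $\mathsf z_i=\mathsf z_j=:\mathsf z$ such that
$$i<r<j\ \text{ and }\ \mathsf z_r\notin\operatorname{st}(\mathsf z)\quad\Longrightarrow\quad h_r=1,\text{ so step }r\text{ crosses }\mathsf z_r.\tag{8}$$

For a wall $\mathsf y\notin\operatorname{st}(\mathsf z)$, call the sector containing $R(\mathsf z)$ its *home sector*. An *excursion* is a pair $(l,l')$ with $i<l<l'<j$ such that $\mathsf z_l=\mathsf z_{l'}\notin\operatorname{st}(\mathsf z)$ and the chambers $c_l,\dots,c_{l'-1}$ all lie outside the home sector of $\mathsf z_l$.

The original word is reduced, so some $r$ satisfies the hypothesis of (8). Since $c_i,c_{j-1}\in R(\mathsf z)$, there is an excursion across $\mathsf z_r$. Choose an excursion $(l,l')$ with $l'-l$ minimal. Let $\mathsf y$ be its wall, and let $\Sigma$ be the home sector of $\mathsf y$.

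Reducedness gives $r$ with $l<r<l'$ and $\mathsf z_r\notin\operatorname{st}(\mathsf y)$. The residue $R(\mathsf z_r)$ contains $c_r$ and lies in one sector of $\mathsf y$. So it is disjoint from $\Sigma$, and in particular from $R(\mathsf z)$. Thus $\mathsf z_r\notin\operatorname{st}(\mathsf z)$, and step $r$ crosses $\mathsf z_r$ by (8).

The connected sets $\Sigma$ and $R(\mathsf y)$ intersect, and neither is crossed by $\mathsf z_r$. So both lie in the home sector of $\mathsf z_r$. This sector therefore contains $c_l$ and $c_{l'-1}$. Hence there is an excursion across $\mathsf z_r$ strictly inside $(l,l')$, contradicting minimality. ∎

Proposition 7.1 gives sufficiency in both parts of Theorem C. With $C=\{1\}$, it gives $(3)\Rightarrow(2)$ in Theorem A. Since $(2)\Rightarrow(1)$ is immediate, **Theorems A and C are proved.**

## 8. Proof of Theorem B

We use Kida's formulation of an argument of Furman [Fu].

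**Theorem** ([Ki, Theorem 3.5]). *Let $G$ be a countable subgroup of a standard Borel group $\mathbf L$. Assume that:*

- *every self-coupling of $G$ admits an almost everywhere $G\times G$-equivariant Borel map to $\mathbf L$, for the left-right action;*
- *the Dirac mass at $1$ is the only probability measure on $\mathbf L$ invariant under conjugation by $G$.*

*Then for every coupling $\Omega$ of $G$ with a countable group $K$, there are a homomorphism $\rho:K\to\mathbf L$ and a Borel map $\Psi:\Omega\to\mathbf L$ such that $\Psi((g,k)\omega)=g\Psi(\omega)\rho(k)^{-1}$ almost everywhere.*

Let $\Gamma$ be fully rigid and all $G_v$ finite. Then $X_G$ is locally finite, and $G$ is a cocompact lattice in $\mathbf L=\operatorname{Aut}(X_G)$. The first hypothesis holds by (7).

For the second, let $\mu$ be a conjugation-invariant probability measure on $\mathbf L$, and let $\mathsf v$ be a wall. The law of $\phi(\mathsf v)$, for $\phi$ distributed according to $\mu$, is a $\mathsf v^\perp$-invariant probability measure on the countable set of walls. A wall $\mathsf w$ of positive mass is thus normalized by a finite-index subgroup of $\mathsf v^\perp$. Since $\mathsf v^\perp$ is essential, $\mathsf v^\perp\subseteq N(\mathsf w)$. Lemma 2.1(a) gives $\mathsf w=\mathsf v$. So almost every $\phi$ fixes all walls, and hence all chambers.

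*Proof of (1).* Let $\Omega$ be a coupling of $G$ and $K$, and take $\rho$ and $\Psi$ as above. For a chamber $c$, put $\Omega_c=\{\omega:\Psi(\omega)(c)=1\}$. These sets partition $\Omega$. Each is a $G$-fundamental domain, so they have a common measure $m_0\in(0,\infty)$. Moreover $k\Omega_c=\Omega_{\rho(k)c}$.

The stabilizer $K_c$ preserves $\Omega_c$ and has a fundamental domain in it, so $K_c$ is finite. Also
$$\sum_{c\in K\backslash X_G}\frac{m_0}{|K_c|}=m(K\backslash\Omega)<\infty .$$
Thus $\ker\rho$ is finite and $\rho(K)$ is discrete. The group $\mathbf L$ acts transitively on chambers with compact open stabilizers. So the sum is a constant multiple of the covolume of $\rho(K)$, which is therefore a lattice.

Conversely, any two lattices in $\mathbf L$ are ME, and a group is ME to its quotient by a finite normal subgroup. ∎

*Proof of (2).* By (1), it suffices to show that $\mathbf L=W_\Gamma\rtimes\operatorname{Aut}(\Gamma)$ when $G=W_\Gamma$. Identify vertices with generators. For $\phi\in\mathbf L$ and a chamber $g$, define $\sigma_g$ by $\phi(gv)=\phi(g)\sigma_g(v)$. Two edges at $g$ span a square exactly when their labels are adjacent, so $\sigma_g\in\operatorname{Aut}(\Gamma)$.

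The chambers $g$ and $gv$ share their walls of types in $\operatorname{st}(v)$. Hence $\sigma=\sigma_g^{-1}\sigma_{gv}$ fixes $\operatorname{st}(v)$ pointwise. For $x\notin\operatorname{st}(v)$, it follows that $\{v,x\}^\perp\subseteq\operatorname{lk}(\sigma(x))$. The set $\{v,x\}$ is marked and $\sigma(x)\neq v$, so $\sigma(x)=x$ by Definition 1.1. Thus $\sigma_g$ does not depend on $g$, and $\phi\in W_\Gamma\rtimes\operatorname{Aut}(\Gamma)$. ∎

## 9. Examples and scope

**Proposition 9.1.**

(a) *If $np^3(1-p)\ge5\log n$, the Erdős–Rényi graph $G(n,p)$ is fully rigid with probability tending to $1$. This includes every constant $p\in(0,1)$.*

(b) *The complement of a graph $\Delta$ of girth at least $7$ and minimum degree at least $3$ is fully rigid.*

*Proof.* When $\Phi=\Gamma$, the inequality in Definition 1.1 already excludes separating stars. Indeed, any two non-adjacent vertices outside $\operatorname{st}(w)$ then have a common neighbour outside $\operatorname{st}(w)$. So we only need to check the inequality.

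(a) Put $q=p^3(1-p)$. Fix $S$ with $|S|\le3$ and $w\notin S$. Each remaining vertex lies in $S^\perp\setminus\operatorname{st}(w)$ independently, with probability at least $q$. The probability that at most one does is at most $(1+nq)e^{-q(n-5)}=O(n^{-5}\log n)$. There are at most $n^4$ pairs $(S,w)$.

(b) A marked set $S$ is connected in $\Delta$. The set $S^\perp\setminus\operatorname{st}(w)$ consists of the $\Delta$-neighbours of $w$ at $\Delta$-distance at least $2$ from $S$. Two neighbours of $w$ within distance $1$ of $S$ would give a cycle of length at most $6$. So at least $\deg_\Delta(w)-1\ge2$ neighbours qualify. ∎

For instance, the complement of the McGee graph, which is cubic of girth $7$, defines an ME-superrigid right-angled Coxeter group on $24$ generators.

**An application of Theorem C.** If $n_C(\mathsf z)\ge2$, then the star of $\mathsf z$ separates $\Gamma_C$. So if the groups in Theorem C are ME, every $H_w$ with non-separating star is OE to a vertex group of $G$.

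Let $\Gamma$ be a pentagon whose vertex groups are $\mathbb Z$ or $F_2$. Let $\Lambda$ consist of two pentagons glued along a star, with infinite vertex groups and with $F_3$ at a vertex outside that star. Then $G$ and $H$ are not ME, since free groups of different ranks are not OE [Ga1]. A question of this kind was left open in [EH, Remark 10.3].

**Scope.** We do not claim that Definition 1.1 is the weakest possible hypothesis for Theorems A and B. The polygons show that some hypothesis beyond $\emptyset$-rigidity is necessary. The classification of all right-angled Coxeter groups remains open.
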